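# Uniqueness of ground states in a constant magnetic field and of positive solutions in anisotropic traps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions two and three, we prove that the ground state of the nonlinear Schrödinger equation with a constant magnetic field is axially symmetric, nondegenerate, and unique up to phase and magnetic translations. This holds for every field strength, every subcritical power and every admissible frequency. The main step is an analogue of Kwong's uniqueness theorem for anisotropic and partial harmonic traps, where solutions are not radial. Its proof replaces ODE oscillation theory by correlation inequalities.

## 1. Introduction

Throughout, $N\ge2$, $p>1$ and $(N-2)p<N+2$. We study
$$(-i\nabla-A)^2u+\lambda u=|u|^{p-1}u\quad\text{in }\mathbb R^N, \tag{1}$$
where the magnetic field $B=dA$ is constant. A *ground state* is a minimizer of $q_A(u)/\|u\|_{p+1}^2$, normalized to solve (1). Here
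$$q_A(u)=\int|\nabla_Au|^2+\lambda|u|^2,\qquad \nabla_A=\nabla-iA,$$
on the space $H^1_A=\{u\in L^2:\nabla_Au\in L^2\}$. Equivalently, a ground state is a nonzero solution of least action.

Semiclassical results such as those of Cingolani, Jeanjean and Tanaka [7] rest on the description of the ground states of a limit problem. In their scaling the magnetic field disappears from that problem. When the field is strong enough to affect the profile, the limit problem is (1); see [9].

We also study the real equation
$$-\Delta u+Vu+\lambda u=u^p,\qquad V(x)=\sum_{i=1}^Nb_i^2x_i^2,\quad b_i\ge0, \tag{2}$$
in $\Sigma=\{u\in H^1:\int Vu^2<\infty\}$.

### Previous results

Esteban and Lions [12] proved that (1) has ground states. Bonheure, Nys and Van Schaftingen [4] proved uniqueness and symmetry for *weak* fields, and described symmetry for large fields as completely open. The same question arises for the optimizers of the magnetic interpolation inequalities of Dolbeault, Esteban, Laptev and Loss [10]. Results at small mass are in [1]. For the nonlocal Pekar analogue, see [16] on weak fields and [29] on axial symmetry and strong fields.

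For (2), uniqueness of positive solutions is due to Kwong [19] when $V=0$. It is also known for isotropic $V$, by ODE methods; see [27] and its references. Partial traps were studied by Bellazzini, Boussaïd, Jeanjean and Visciglia [2]. For these, uniqueness of ground states is known in asymptotic regimes [17, 28]. Chen, Wang, Zhang and Zhong [6] recently proved that all positive solutions are symmetric, and listed uniqueness and nondegeneracy as open.

### New results

Write $z=(x,y)\in\mathbb R^d\times\mathbb R^m=\mathbb R^N$, with $d\geq 2$ even and $m\geq0$. Let
$$A(x,y)=(bJx,0),\qquad b>0,\quad J^T=-J,\quad J^2=-I. \tag{3}$$
For $N=2,3$, every nonzero constant field has this form after a rotation and a change of gauge, with $d=2$ and $b=|B|/2$. The bottom of the spectrum of $(-i\nabla-A)^2$ is $db$.

**Theorem 1.** *Let $A$ be as in (3) and let $\lambda>-db$.*

*(a) The ground states of (1) are exactly the functions*
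$$e^{i\theta}e^{iA(a)\cdot z}\,U(z-a),\qquad \theta\in\mathbb R,\ a\in\mathbb R^N,$$
*where $U=U(|x|,|y|)$ is a positive ground state of (2) with $V=|A|^2$. Such a $U$ exists and is strictly decreasing in $|x|$ and $|y|$.*

*(b) Suppose that $m\le1$ or $p\ge2$. In particular, this covers all cases with $N=2,3$. Then $U$ is unique, and the solutions $w\in H^1_A$ of*
$$(-i\nabla-A)^2w+\lambda w=U^{p-1}w+(p-1)U^{p-1}\operatorname{Re}w \tag{4}$$
*form the real span of $iU$ and $\partial_jU+iA_jU$, $1\le j\le N$.*

By (a), the least action is strictly increasing in $b$. In [4], monotonicity was obtained for weak fields.

**Theorem 2.** *Let $\lambda>-\sum_ib_i$. Assume that $p\ge2$, or that at least $N-1$ of the $b_i$ coincide. Then (2) has exactly one positive solution $U\in\Sigma$, up to translations in the variables with $b_i=0$. Moreover,*
$$\ker(-\Delta+V+\lambda-pU^{p-1})=\operatorname{span}\{\partial_iU:\ b_i=0\}.$$

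This covers every harmonic trap for the cubic equation in $\mathbb R^3$. It settles the problem in [6] completely for $N\le3$.

We do not treat the remaining traps when $1<p<2$, nor fields in dimension $N\geq4$ with several distinct nonzero frequencies. Some restriction on the nonlinearity is necessary: for sums of powers, positive solutions need not be unique even when $V=0$ [8].

### Method and credits

We first show that positive solutions of (2) are log-supermodular. The proof uses the sliding method [3] in doubled variables. It follows that the linearized operator has a second eigenfunction whose quotient by the first is monotone, as happens for monotone spin systems [23]. The FKG inequality [13] then gives nondegeneracy of solutions of Morse index one.

Continuation, as in [14, 20], gives uniqueness among these solutions. A parabolic argument in the spirit of Matano [22] excludes higher index.

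Theorem 1(a) builds on Erdős's planar magnetic rearrangement [11], with a completion of the square like that of Loss and Thaller [21]. The work [29] also cites [11], and its symmetry argument for the Pekar functional may overlap with ours. The main new ideas here are those behind Theorems 1(b) and 2.

## 2. Preliminaries

Sections 2–7 concern (2). Group equal frequencies, so that
$$\mathbb R^N=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_k},\qquad V=\sum_j\beta_j^2r_j^2,$$
where $r_j$ is the norm of the $j$-th component. The hypothesis of Theorem 2 becomes
$$p\ge2,\quad\text{or}\quad k=1,\quad\text{or}\quad k=2\text{ and }d_2=1. \tag{H}$$
We assume (H) only in Sections 4–7.

A *block direction* is a unit vector in one of the factors. It is *free* if $\beta_j=0$. A function is *symmetric* if it depends only on $r=(r_1,\dots,r_k)\in[0,\infty)^k$. The words *increasing* and *decreasing* refer to symmetric functions and are meant in the weak sense, in each $r_j$. We write $f_\pm=\max(\pm f,0)$.

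Put $H=-\Delta+V+\lambda$ and $\omega=\lambda+\sum b_i>0$. The quadratic form of $H$ is
$$q(f)=\sum_i\|(\partial_i+b_ix_i)f\|_2^2+\omega\|f\|_2^2. \tag{5}$$
It is equivalent to the squared norm of $\Sigma$. Let $S=\inf q(f)/\|f\|_{p+1}^2>0$.

A *solution* means a positive solution of (2) in $\Sigma$. For a solution $u$, set
$$L_-=H-u^{p-1},\qquad L_+=H-pu^{p-1}.$$
Then $L_-\ge0$, $\ker L_-=\mathbb Ru$, and $L_+u=-(p-1)u^p$. The essential spectra of both operators lie in $[\omega,\infty)$. The *index* of $u$ is the number of negative eigenvalues of $L_+$. It is at least one.

We use three standard facts.

* **Existence.** The infimum $S$ is attained, by concentration-compactness modulo translations in free directions. A normalized positive minimizer is a solution of index one.

* **Decay.** Solutions are smooth and decay exponentially, with their derivatives up to order three. Eigenfunctions of $L_\pm$ below $\omega$ decay exponentially. Solutions of (1) and (4) in $H^1_A$ are $C^2$ and decay exponentially with their gradients. These statements follow from the subcritical bootstrap, Agmon's estimate and local elliptic estimates. Agmon's estimate uses the lower bound $\omega\|\cdot\|_2^2$ for $q$ and $q_A$.

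* **Picone's inequality.** Let $L=-\Delta+W$. Suppose that $\zeta>0$ and $L\zeta\ge0$ in an open set $\Omega$. Then
$$\langle Lf,f\rangle\ge\int_\Omega\frac{L\zeta}{\zeta}f^2+\int_\Omega\zeta^2|\nabla(f/\zeta)|^2 \tag{6}$$
for $f$ in the form closure of $C_c^\infty(\Omega)$. For test functions this is an identity, and Fatou's lemma gives the general case.

The next lemma is the usual moving plane argument; compare [6].

**Lemma 3.** *After a translation in free directions, every solution is symmetric and satisfies $\partial_{r_j}u<0$ for $r_j>0$.*

*Proof.* Let $e$ be a block direction and let $x^t$ be the reflection of $x$ in $\{e\cdot x=t\}$. If $e$ is not free, take $t\ge0$. On $\{e\cdot x>t\}$, the function $D_t=u(x^t)-u(x)$ satisfies $HD_t\ge u(x^t)^p-u(x)^p$. The inequality is strict if $e$ is not free and $t>0$.

Testing with $\zeta=(D_t)_-\mathbf 1_{\{e\cdot x>t\}}$ gives
$$S\|\zeta\|_{p+1}^2\le p\|u\mathbf 1_{\{\zeta>0\}}\|_{p+1}^{p-1}\|\zeta\|_{p+1}^2 .$$
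Thus $D_t\ge0$ for large $t$. Also, if $D_t>0$, then $D_{t'}\ge0$ for admissible $t'$ near $t$. By the strong maximum principle, $D_t\geq0$ implies $D_t>0$ or $D_t\equiv0$.

So the plane moves to $t=0$ if $e$ is not free, and to a plane of symmetry if $e$ is free. Hopf's lemma gives strict monotonicity beyond the final plane. Apply this to every $e$, and place a maximum point of $u$ at the origin. ∎

From now on, solutions are taken to be symmetric.

**Lemma 4.** *Let $e$ be a block direction.*

1. *$L_+\ge0$ on functions in $\Sigma$ that vanish outside $\{e\cdot x>0\}$.*
2. *Let $\Omega\subset\{e\cdot x>0\}$ be open and let $c\geq0$. Suppose that $Z\in\Sigma\cap C^2$ vanishes on $\partial\Omega$ and at infinity, and that $(L_++c)Z>0$ in $\Omega$. Then $Z\ge0$ in $\Omega$.*
3. *Eigenfunctions of $L_+$ with negative eigenvalue are symmetric. Every element of $\ker L_+$ is the sum of a symmetric element and derivatives of $u$ in free directions.*

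*Proof.* On the half-space, $\zeta=-\partial_eu$ is positive and $L_+\zeta=(\partial_eV)u\ge0$. Hence (6) gives part 1. For part 2, test with $(Z+\varepsilon)_-\mathbf 1_\Omega$, let $\varepsilon\downarrow0$, and use part 1.

For part 3, let $L_+v=\mu v$ with $\mu\le0$. We may assume that $v$ is orthogonal to the derivatives of $u$ in free directions. Let $R_e$ be the reflection in $e^\perp$, and apply (6) to $v-v\circ R_e$ on the half-space. This function vanishes, unless $\mu=0$, $e$ is free, and it is a multiple of $\partial_eu$. In that case it vanishes by orthogonality. The reflections $R_e$ generate $\prod_j O(d_j)$, so $v$ is symmetric. ∎

## 3. Correlation inequalities

Let $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum. A function $W$ is *supermodular* if
$$W(r\vee s)+W(r\wedge s)\ge W(r)+W(s).$$
For smooth $W$, this means $\partial_{r_i}\partial_{r_j}W\ge0$ for $i\ne j$.

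Let $\mathcal M$ be the set of positive, continuous, decreasing functions whose logarithm is supermodular. It is closed under products and positive powers.

On symmetric functions, Lebesgue measure becomes a product measure on $[0,\infty)^k$. We use the four functions theorem of Ahlswede and Daykin in the form [18, Theorem 2.1]:

> For a $\sigma$-finite product measure, if $f_i\ge0$ and $f_1(r)f_2(s)\le f_3(r\vee s)f_4(r\wedge s)$ for all $r,s$, then $\int f_1\int f_2\le\int f_3\int f_4$.

**Lemma 5.** *Let $f\in\mathcal M$, and let $g,h$ be increasing.*

1. *(FKG.) If $f,fg,fh,fgh\in L^1$, then $\int f\int fgh\ge\int fg\int fh$. The inequality is strict if $g$ is continuous and nonconstant, and $h$ is $C^1$ with all $\partial_{r_j}h>0$ on $(0,\infty)^k$.*
2. *For $t>0$ we have $e^{-tH}f\in\mathcal M$. If $fg\in L^2+L^\infty$, then $e^{-tH}(fg)/e^{-tH}f$ is increasing.*
3. *For $a,c>0$, the functions $1+cf^a$ and $e^{cf^a}$ belong to $\mathcal M$.*

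*Proof.* After adding constants, assume $g,h\ge0$.

(1) Apply the four functions theorem to $fg,fh,fgh,f$. Suppose that equality holds under the additional assumptions. For $\zeta\in C_c^\infty((0,\infty)^k)$ and small $\varepsilon$, both $h\pm\varepsilon\zeta$ are increasing. Hence $\int f\int fg\zeta=\int fg\int f\zeta$ for all such $\zeta$. This forces $g$ to be constant.

(2) By Mehler's formula, the kernel of $e^{-tH}$ is a product, over the blocks, of kernels
$$Ce^{-a|x|^2-a|y|^2+\gamma x\cdot y},\qquad 0<\gamma\le2a.$$
Each acts by Gaussian convolution, dilation, and multiplication by a decreasing function. Hence $e^{-tH}$ preserves decreasing functions.

The spherical average of such a kernel is $e^{-ar^2-as^2}\sum_nc_n(rs)^{2n}$, with $c_n>0$. It is log-supermodular in $(r,s)$, because $\xi\mapsto\log\sum c_ne^{2n\xi}$ is convex. Thus, if $K(r,s)$ is the kernel of $e^{-tH}$ on symmetric functions, then $f_r(s)=K(r,s)f(s)$ is jointly log-supermodular.

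Apply the four functions theorem to $f_r,f_{r'},f_{r\vee r'},f_{r\wedge r'}$ for the first claim. For the second, apply it to $f_rg,f_{r'},f_{r'}g,f_r$ with $r\le r'$.

(3) Let $\ell_1,\ell_2,\ell_3,\ell_4$ be the values of $\log f$ at $r\wedge s,r,s,r\vee s$. Then $\ell_1\ge\max(\ell_2,\ell_3)$ and $\ell_4\ge\ell_2+\ell_3-\ell_1$. Hence
$$\Phi(\ell_1)+\Phi(\ell_4)\ge\Phi(\ell_2)+\Phi(\ell_3)$$
for every convex increasing $\Phi$. Take $\Phi(\ell)=\log(1+ce^{a\ell})$ or $\Phi(\ell)=ce^{a\ell}$. ∎

**Lemma 6.** *Let $W$ be bounded, with $e^W\in\mathcal M$. Suppose that the bottom of the spectrum of $L=H-W$ is an eigenvalue $\mu$, with eigenfunction $\phi>0$. Then $\phi\in\mathcal M$. If $g$ is increasing and $\phi g\in L^2$, then $e^{-tL}(\phi g)/\phi$ is increasing.*

*Proof.* By Trotter's formula, $T_n=(e^{-tH/n}e^{tW/n})^n$ converges strongly to $e^{-tL}$. By Lemma 5(2), $T_n$ preserves $\mathcal M$, and $T_n(fg)/T_nf$ is increasing for $f\in\mathcal M$.

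The inequalities defining these properties pass to continuous positive $L^2$ limits, by almost everywhere convergence of a subsequence. For a Gaussian $f$, the functions $e^{-t(L-\mu)}f$ therefore lie in $\mathcal M$. They converge to a positive multiple of $\phi$, so $\phi\in\mathcal M$. Taking $f=\phi$ gives the last assertion. ∎

## 4. Every solution is log-supermodular

**Proposition 7.** *Every solution $u$ belongs to $\mathcal M$.*

*Proof.* For $k=1$ there is nothing to prove.

**The case $p\ge2$.** Let $e,e'$ be directions in different blocks. On $\{e\cdot x>0,\ e'\cdot x>0\}$,
$$L_+u_{ee'}=p(p-1)u^{p-2}u_eu_{e'}-V_eu_{e'}-V_{e'}u_e>0,$$
and $u_{ee'}$ vanishes on the boundary. Lemma 4(2) gives $\partial_{r_i}\partial_{r_j}u\ge0$ for $i\neq j$. Since $p\ge2$ and $u$ is decreasing, $u^{p-1}$ is also supermodular. Apply Lemma 6 to $L_-$.

**The case $k=2$, $d_2=1$.** Consider
$$\mathcal O=\{(x,s,y,t)\in(\mathbb R^{N-1}\times\mathbb R)^2:\ |x|<|y|,\ |s|<t\}.$$
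For $\tau\ge0$, put
$$u_1=u(x,s),\quad u_2=u(x,t+\tau),\quad u_3=u(y,s),\quad u_4=u(y,t),$$
$$\nu=u_2u_3/u_1,\qquad D_\tau=u_1u_4-u_2u_3=u_1(u_4-\nu).$$
We must show that $D_0\ge0$ in $\mathcal O$. Lemma 3 gives $D_\tau\ge0$ on $\partial\mathcal O$, and $u_1>\max(u_2,u_3)$ in $\mathcal O$. Consequently, in $\mathcal O$,
$$\nu<\min(u_2,u_3),\qquad u_2^{p-1}+u_3^{p-1}<u_1^{p-1}+\nu^{p-1}.$$

Let $\mathbf H=H_{x,s}+H_{y,t}$. Since $V(x,s)+V(y,t)\le V(x,t+\tau)+V(y,s)$, we have
$$\mathbf H(u_2u_3)\le(u_2^{p-1}+u_3^{p-1})u_2u_3.$$
Therefore
$$(\mathbf H-u_1^{p-1})D_\tau>u_1(u_4^p-\nu^p)\quad\text{in }\mathcal O. \tag{7}$$
Evaluating (7) at a hypothetical interior zero shows that $D_\tau\ge0$ implies $D_\tau>0$ in $\mathcal O$.

On $\mathbb R^{2N}$ we have $\mathbf H-u_1^{p-1}=(L_-)_{x,s}+H_{y,t}\ge\omega$. This operator is also at least $-\Delta-C$. So its form dominates $2c\|\cdot\|_{H^1}^2$ for some $c>0$. Testing (7) with $\zeta=(D_\tau)_-\mathbf 1_{\mathcal O}$ gives
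$$2c\|\zeta\|_{H^1}^2\le p\int\nu^{p-1}\zeta^2 .$$

Now $\nu\le\min\{u(0,t+\tau),u(y,0)\}$. For large $\tau$, this gives $p\nu^{p-1}\le c$ throughout $\mathcal O$, so $\zeta=0$. For every $\tau\geq0$, the same bound holds outside a fixed bounded set $K\subset\mathcal O$. The Hölder and Sobolev inequalities then yield
$$c\|\zeta\|_{H^1}^2\le C\,|K\cap\{D_\tau<0\}|^{1/N}\|\zeta\|_{H^1}^2 .$$
If $D_{\tau_0}>0$ in $\mathcal O$, the measure on the right tends to zero as $\tau\to\tau_0$. Hence $\{\tau\geq0:D_\tau\ge0\text{ in }\mathcal O\}$ is nonempty, closed and open in $[0,\infty)$. It therefore contains $0$. ∎

## 5. Solutions of index one are nondegenerate

Let $\mu_1<0$ be the lowest eigenvalue of $L_+$, with eigenfunction $\varphi>0$. By Proposition 7 and Lemma 5(3), Lemma 6 applies to both $L_+$ and $L_-$. In particular, $\varphi\in\mathcal M$.

**Lemma 8.** *Suppose that $L_+$, restricted to symmetric functions, has a second eigenvalue $\mu_2\le0$. Then it has a corresponding eigenfunction $\varphi g$, with $g$ continuous, increasing and nonconstant.*

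*Proof.* Let $\Pi$ be the projection onto this eigenspace. The functions $\varphi\mathbf 1_{\{r\ge a\}}$ span a dense subspace of the symmetric $L^2$ functions. So $\Pi(\varphi g_0)\ne0$ for some bounded increasing $g_0$. Subtract a constant from $g_0$ so that $\varphi g_0\perp\varphi$. Then
$$e^{-t(L_+-\mu_2)}(\varphi g_0)\longrightarrow\Pi(\varphi g_0)=:\varphi g\qquad(t\to\infty).$$
By Lemma 6, $g$ is increasing. It is nonconstant because $0\ne\varphi g\perp\varphi$. ∎

**Proposition 9.** *If $u$ has index one, then $\ker L_+$ is spanned by the derivatives of $u$ in free directions.*

*Proof.* Otherwise $\mu_2=0$, by Lemma 4(3). Let $v=\varphi g$ be given by Lemma 8. Set
$$h=\lambda+2V-c\,u^{p-1},\qquad c=1-\frac{N(p-1)}{2(p+1)}.$$
Subcriticality means that $c>0$. Hence $\partial_{r_j}h>0$ on $(0,\infty)^k$.

For $w=x\cdot\nabla u+\frac N{p+1}u$, differentiation of (2) and integration by parts give
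$$L_+w=-2uh,\qquad\int u^pw=0.$$
Combining these with $L_+u=-(p-1)u^p$ and $L_+v=0$, we obtain
$$\int u^2h=0,\qquad\int uvh=0,\qquad\int u^pv=0. \tag{8}$$

Consider $F(t)=\langle v,e^{-tL_-}(uh)\rangle$. The second identity in (8) gives $F(0)=0$. The first says that $uh\perp\ker L_-$, so $F(t)\to0$ as $t\to\infty$.

On the other hand, $L_-v=(p-1)u^{p-1}v$. Therefore
$$F'(t)=-(p-1)\int(u^p\varphi)\,g\,h_t,\qquad h_t=\frac{e^{-tL_-}(uh)}u .$$
Here $u^p\varphi\in\mathcal M$, and $\int u^p\varphi g=0$ by (8). By Lemma 6, $h_t$ is increasing. Lemma 5(1) gives $F'(t)\le0$ for all $t$, and $F'(0)<0$. This contradicts $F(0)=F(\infty)=0$. ∎

## 6. There is only one solution of index one

For $0\le\tau\le1$, let
$$H_\tau=-\Delta+\tau^2V+\omega-\tau\sum_i b_i,$$
with form $q_\tau$ and form domain $\Sigma_\tau$. We keep the block decomposition fixed. All preceding results apply to $H_\tau$. By (5), $q_\tau\ge c\|\cdot\|_{H^1}^2$ uniformly in $\tau$.

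Let $\mathcal S$ be the set of pairs $(\tau,u)$, where $u\in\Sigma_\tau$ is a symmetric positive solution of $H_\tau u=u^p$.

**Lemma 10.** *The set $\mathcal S$ is compact for convergence of $\tau$ together with convergence of $u$ in $L^{p+1}$ and locally uniformly.*

*Proof.* The values $u(0)=\max u$ are bounded on $\mathcal S$. Otherwise, rescaling at the origin gives a bounded positive solution of $-\Delta w=w^p$ in $\mathbb R^N$. There is none for subcritical $p$, by [15] if $N\geq3$ and by superharmonicity if $N=2$. Elliptic estimates now give local compactness.

For $\chi\in C_c^1$ supported in a half-space $\{\pm x_i>0\}$, Lemma 4(1) gives
$$0\le\langle L_+(\chi u),\chi u\rangle=\int u^2|\nabla\chi|^2-(p-1)\int u^{p+1}\chi^2 .$$
Take $\chi=\eta^\ell$, with $\eta\geq0$ and $\ell=\frac{p+1}{p-1}$. Hölder's inequality yields
$$\int u^{p+1}\eta^{2\ell}\le C\int|\nabla\eta|^{2\ell}.$$
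Cover each dyadic annulus using $2N$ rescaled cutoffs. Since $2\ell>N$, summation gives
$$\int_{|x|>R}u^{p+1}\le CR^{N-2\ell}.$$
This proves precompactness in $L^{p+1}$. Finally, $c\|u\|_{p+1}^2\le q_\tau(u)=\|u\|_{p+1}^{p+1}$. So every limit is nonzero and belongs to the appropriate $\Sigma_\tau$. It is positive by the strong maximum principle. ∎

**Proposition 11.** *Equation (2) has exactly one symmetric solution $U$ of index one.*

*Proof.* The operators $G_\tau=H_\tau^{-1}:L^{(p+1)/p}\to H^1$ are uniformly bounded. If $\tau_n\to\tau$ and $f_n\rightharpoonup f$, then $G_{\tau_n}f_n\rightharpoonup G_\tau f$ in $H^1$, by passing to the limit in the equation. This has two consequences.

* For fixed $f$, the map $\tau\mapsto G_\tau f$ is continuous into $L^{p+1}$. Indeed, $q_{\tau_n}(G_{\tau_n}f)=\langle f,G_{\tau_n}f\rangle\to q_\tau(G_\tau f)$. Every term in (5) is weakly lower semicontinuous, so the $L^2$ norms converge. Interpolation gives the claim.
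* For $W\in L^{(p+1)/(p-1)}$, multiplication by $W$ is compact from $H^1$ to $L^{(p+1)/p}$. Hence $WG_\tau$ is compact and norm continuous in $\tau$. So is its adjoint $G_\tau W$ on $L^{p+1}$.

On symmetric $L^{p+1}$ functions, define $\mathcal F(\tau,u)=u-G_\tau u_+^p$. Its zeros with $u\neq0$ form $\mathcal S$. Both $\mathcal F$ and $D_u\mathcal F=I-K$ are continuous, where $K=pG_\tau u_+^{p-1}$ is compact.

The operator $K$ maps into $\Sigma_\tau$ and is self-adjoint for $q_\tau$. By Lemma 4(3) and the min-max principle, the index of a solution is the number of eigenvalues of $K$ greater than $1$. This number is lower semicontinuous. So the set $\mathcal S_1\subset\mathcal S$ of solutions of index one is closed, and hence compact.

On $\mathcal S_1$, Proposition 9 shows that $1$ is not an eigenvalue of $K$. Thus $\mathcal S_1$ is open in $\mathcal S$. By the implicit function theorem, the projection $\mathcal S_1\to[0,1]$ is a local homeomorphism. By compactness, all its fibres have the same finite cardinality.

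At $\tau=0$, the equation is $-\Delta u+\omega u=u^p$. Its positive $H^1$ solution is unique up to translation [19]. So each fibre has at most one point. The fibre at $\tau=1$ contains a ground state. ∎

## 7. Excluding higher index

**Proposition 12.** *If a solution $u$ has index at least two, then there are solutions $u^\flat,u^\sharp$ with $u^\flat(0)<u(0)<u^\sharp(0)$.*

*Proof.* For $(\sigma,\rho)\in(0,\infty)\times\mathbb R$, let $w$ solve
$$w_t+Hw=w^p,\qquad w(0)=e^\rho u^\sigma.$$
We use standard semilinear parabolic theory in $L^2\cap C_0(\mathbb R^N)$; see [26]. The comparison principle holds, and solutions continue as long as they stay bounded. For $t>0$, $w(t)\in\Sigma$ depends in a $C^1$ way on $(\sigma,\rho)$. The energy
$$E(w)=\tfrac12q(w)-\tfrac1{p+1}\int w^{p+1}$$
satisfies $\frac d{dt}E(w)=-\|w_t\|_2^2$.

**Step 1: order properties.** Consider the scheme
$$w_{i+1}=e^{-\delta H}\big((1+\delta w_i^{p-1})w_i\big),\qquad w_0=w(0),\quad\delta=t/n.$$
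Its derivatives with respect to $\sigma$ or $\rho$ obey
$$z_{i+1}=e^{-\delta H}\big((1+\delta pw_i^{p-1})z_i\big).$$
These recursions are Riemann sums for Duhamel's formula. By Gronwall's inequality, $w_n$ and its first parameter derivatives converge uniformly to those of $w(t)$, whenever $t$ is less than the existence time.

Initially, $w_0=\partial_\rho w_0\in\mathcal M$, and $\partial_\sigma w_0/\partial_\rho w_0=\log u$ is decreasing. By Lemma 5(2) and (3), at every step $w_i$ and $\partial_\rho w_i$ lie in $\mathcal M$, and $\partial_\sigma w_i/\partial_\rho w_i$ is decreasing.

Hence $w(t)$, $\partial_\rho w(t)>0$ and $\partial_\sigma w(t)/\partial_\rho w(t)$ are decreasing. For any $c\in\mathbb R$, the function $z=(\partial_\sigma+c\,\partial_\rho)w(t)$ therefore satisfies
$$z(0)<0\ \Rightarrow\ z<0\text{ everywhere},\qquad z(0)\ge0\ \Rightarrow\ z\le z(0)\text{ everywhere}. \tag{9}$$

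Each $w_i(x)$ is also convex in $(\sigma,\rho)$, by induction. Thus the set $\mathcal G$ of parameters for which $w$ is global is convex.

**Step 2: bounds.** For every $\varepsilon>0$, there is $C_\varepsilon$ such that all global solutions in our family satisfy
$$\|w(t)\|_\infty=w(t,0)\le C_\varepsilon\qquad(t\ge\varepsilon). \tag{10}$$
This is the rescaling argument of [24]. Suppose that $M_n(t)=w^{(n)}(t,0)^{p-1}$ satisfies $M_n(s_n)\to\infty$, with $s_n\ge\varepsilon$. Let $t_n$ maximize $(\varepsilon/2-|t-s_n|)M_n(t)$, and call the maximum $2R_n$. Then $R_n\to\infty$, $M_n(t_n)\to\infty$, and
$$M_n(t)\le2M_n(t_n)\quad\text{for }|t-t_n|\le R_n/M_n(t_n).$$
Rescaling at $(t_n,0)$ gives, in the limit, a bounded positive solution of $w_t-\Delta w=w^p$ on $\mathbb R\times\mathbb R^N$. Quittner's Liouville theorem [25] says that there is none for subcritical $p$. This proves (10).

Mehler's formula gives $\|e^{-tH}\|_{\infty\to\infty}\le2^{N/2}e^{-\omega t}$. So there is $\delta_0>0$ such that $w$ is global whenever $\|w(t)\|_\infty<\delta_0$ at some time.

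**Step 3: threshold solutions.** Define
$$\bar\rho(\sigma)=\sup\{\rho:(\sigma,\rho)\in\mathcal G\}.$$
This is finite, by Step 2 and the bound $w(1)\ge e^\rho e^{-H}u^\sigma$. It is concave, and hence locally Lipschitz.

Let $w^\sigma$ be the solution with $\rho=\bar\rho(\sigma)$. By (10) and continuous dependence, $w^\sigma$ is global. Also $w^\sigma(t,0)\ge\delta_0$ for all $t$, since otherwise a slightly larger $\rho$ would give a global solution.

We have $\bar\rho(1)=0$, so $w^1=u$. Indeed, for $\sigma=1$ and $\rho>0$, convexity of $s\mapsto s^p$ gives
$$\frac d{dt}\int(w-u)\varphi\ge|\mu_1|\int(w-u)\varphi>0,$$
which is incompatible with (10).

Fix $t$, and suppose that $\bar\rho$ is differentiable at $\sigma$. We claim that $\frac d{d\sigma}w^\sigma(t,0)\ge0$. Otherwise, there is $c>\bar\rho'(\sigma)$ such that $(\partial_\sigma+c\partial_\rho)w(t,0)<0$ near $(\sigma,\bar\rho(\sigma))$. By (9), for small $\varepsilon>0$ the solution with parameters $(\sigma+\varepsilon,\bar\rho(\sigma)+c\varepsilon)$ lies below $w^\sigma$ at time $t$. It is therefore global, contradicting $c>\bar\rho'(\sigma)$.

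We may now integrate the second implication in (9) along the graph of $\bar\rho$. This gives
$$w^{\sigma'}(t,x)-w^\sigma(t,x)\le w^{\sigma'}(t,0)-w^\sigma(t,0)\qquad(\sigma<\sigma'). \tag{11}$$

**Step 4: the energy drops.** Let $c$ be a one-sided derivative of $\bar\rho$ at $1$, and put $z_0=u(\log u+c)$. Fix $T>0$. As $\varepsilon\to0$ from the corresponding side,
$$w^{1+\varepsilon}(T)=u+\varepsilon z_T+o(\varepsilon)\ \text{ in }\Sigma,\qquad z_T=e^{-TL_+}z_0.$$
Hence
$$E(w^{1+\varepsilon}(T))=E(u)+\tfrac12\varepsilon^2\langle L_+z_T,z_T\rangle+o(\varepsilon^2).$$

By Lemma 4(3), $\mu_2<0$. Let $\varphi g$ be the eigenfunction from Lemma 8. Apply the strict FKG inequality with $f=u\varphi$ and $h=-\log u-c$. It shows that $z_0$ cannot be orthogonal to both $\varphi$ and $\varphi g$. Thus $z_0$ has a nonzero component in the negative spectral subspace, and $\langle L_+z_T,z_T\rangle\to-\infty$ as $T\to\infty$.

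Consequently, on each side of $1$ there is a $\sigma$ with $E(w^\sigma(T))<E(u)$ for some $T$.

**Step 5: passage to the limit.** Let $w=w^\sigma$ for such a $\sigma$, and let $y(t)=\|w(t)\|_2^2$. Then
$$y'=2\langle w,w_t\rangle=(p-1)q(w)-2(p+1)E(w). \tag{12}$$
The energy stays nonnegative, by Levine's classical argument. Indeed, if $E<0$ at some time, then (12) and $(y')^2\le-4yE'$ show that $-E/y^{(p+1)/2}$ is nondecreasing from then on. This gives $y'\ge c'y^{(p+1)/2}$ with $c'>0$, contradicting global existence.

So there are $t_n\to\infty$ with $\|w_t(t_n)\|_2\to0$. By (12), $w(t_n)$ is bounded in $\Sigma$. By (10) and parabolic estimates, a subsequence converges weakly in $\Sigma$ and locally uniformly. The limit $u_\infty$ solves (2), and it is positive because $u_\infty(0)\ge\delta_0$. Moreover, by (12),
$$E(u_\infty)=\frac{p-1}{2(p+1)}q(u_\infty)\le\lim E(w(t_n))<E(u).$$
In particular, $u_\infty\ne u$.

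Call this limit $u^\sharp$ if $\sigma>1$, and $u^\flat$ if $\sigma<1$. By (11),
$$u^\sharp-u\le u^\sharp(0)-u(0),\qquad u-u^\flat\le u(0)-u^\flat(0).$$
Distinct solutions $u,\tilde u$ cannot be ordered, because $\int u\tilde u(u^{p-1}-\tilde u^{p-1})=0$. Both right-hand sides are therefore positive. ∎

**Proof of Theorem 2.** By Lemma 10, $u(0)$ attains its maximum and its minimum on the set of symmetric solutions. By Proposition 12, every solution attaining either extreme has index one. By Proposition 11, it equals $U$.

The maximum and minimum thus coincide. Every solution therefore attains them and equals $U$. Proposition 9 gives the kernel. ∎

## 8. Symmetry of magnetic ground states

Now let $A$ be as in (3). Put
$$r=|x|,\qquad V=b^2r^2,\qquad\omega=\lambda+db,\qquad\mathsf a=\partial_r+br.$$
We use the Pólya–Szegő inequality $\|\nabla f^*\|_2\le\|\nabla f\|_2$ for the symmetric decreasing rearrangement of $f\geq0$. We also use its equality case [5]: if equality holds and $\nabla f^*\neq0$ almost everywhere on $\{0<f^*<\sup f\}$, then $f$ is a translate of $f^*$.

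**Lemma 13.** *Let $u\in C^2(\mathbb R^d;\mathbb C)$ decay exponentially with its gradient, and let $F=|u|^*$. Then*
$$\int_{\mathbb R^d}|(\nabla-ibJx)u|^2\ge\int_{\mathbb R^d}\big((\mathsf aF)_-^2+db\,F^2\big). \tag{13}$$
*Suppose that equality holds, and that $F$ is positive and $C^1$ with $\mathsf aF<0$ for $r>0$. Then $|u|$ is a translate of $F$.*

*Proof.* On $\{u\ne0\}$, write locally $u=fe^{i\vartheta}$ with $f=|u|$. The field $Y=J\nabla\vartheta+bx$ is globally defined on that set. It satisfies
$$\operatorname{div}Y=db,\qquad|(\nabla-ibJx)u|^2=|\nabla f|^2+f^2|Y|^2 .$$
For a Borel function $c:(0,\infty)\to[0,1]$, put
$$C(t)=\int_0^ts\,c(s)\,ds,\qquad\Gamma(t)=\int_0^t\sqrt{1-c(s)^2}\,ds.$$
Expanding $|fY+c(f)\nabla f|^2\ge0$ gives
$$|\nabla f|^2+f^2|Y|^2\ge|\nabla\Gamma(f)|^2-2Y\cdot\nabla C(f).$$

The Lipschitz function $(C(f)-C(\varepsilon))_+$ has compact support in $\{u\ne0\}$. Integrate by parts and let $\varepsilon\downarrow0$, using $f|Y||\nabla f|\in L^1$. This gives $-\int Y\cdot\nabla C(f)=db\int C(f)$.

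By Pólya–Szegő and equimeasurability, the left side of (13) is therefore at least
$$\int|\nabla\Gamma(F)|^2+2db\int C(F)=\int\Big((1-c(F)^2)|F'|^2+2br\,c(F)F|F'|\Big).$$
The monotone function $F$ is injective on the set where $F'$ exists and is negative. We may thus choose
$$c(F(r))=\min\{1,\ brF/|F'|\}$$
on that set, and $c=1$ at all other values. The last integrand becomes $(|F'|-brF)_+^2+2brF|F'|$. Since $\int2brF|F'|=db\int F^2$, we obtain (13).

Under the additional assumptions, $c<1$ on $(0,F(0))$. So $\Gamma$ is strictly increasing on $[0,F(0)]$, and $\nabla\Gamma(F)\ne0$ away from the origin. The equality case of Pólya–Szegő, applied to $\Gamma(f)$, finishes the proof. ∎

**Proof of Theorem 1(a).** For real $f$ we have $q_A(f)=q(f)$. We first prove that
$$q_A(u)\ge S\|u\|_{p+1}^2\qquad(u\in H_A^1). \tag{14}$$

**Step 1: rearrangement.** Let $u\neq0$ be $C^2$ and decay exponentially with its gradient. Such functions are dense, and they include all ground states. Let $F(\cdot,y)$ be the rearrangement of $|u(\cdot,y)|$ in $x$. Then $F$ is Lipschitz and decays exponentially.

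Rearrangement is an $L^2$ contraction. Applying this to difference quotients in $y$ gives $\|\nabla_yF\|_2\le\|\nabla_y|u|\|_2$. Together with Lemma 13 on each slice, this yields
$$q_A(u)\ge R(F):=\int\big((\mathsf aF)_-^2+|\nabla_yF|^2+\omega F^2\big). \tag{15}$$

**Step 2: an auxiliary linear problem.** Let
$$\kappa=\min_\phi\frac{q(\phi)}{\int F^{p-1}\phi^2}.$$
The minimum is attained because $F\to0$ at infinity. The minimizer $\phi>0$ is the lowest eigenfunction of $H-\kappa F^{p-1}$.

We claim that $\phi$ is radial in $x$ and that
$$\mathsf a\phi\le0. \tag{16}$$
Consider the positive functions $f$ for which $e^{br^2/2}f$ is radially nonincreasing in $x$. Multiplication by $e^{t\kappa F^{p-1}}$ preserves this class. So does $e^{-tH}$, because $e^{br^2/2}e^{-tH}e^{-br^2/2}$ is a constant times a Gaussian convolution followed by a dilation in $x$. Trotter's formula and the limit $t\to\infty$ now prove (16), as in Lemma 6.

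Let $G=(F-\varepsilon)_+$, and test $H\phi=\kappa F^{p-1}\phi$ with $G^2/\phi$. By (5),
$$\kappa\int F^{p-1}G^2=\int\Big(2\frac G\phi\,\mathsf a\phi\,\mathsf aG-\frac{G^2}{\phi^2}(\mathsf a\phi)^2+2\frac G\phi\nabla_y\phi\cdot\nabla_yG-\frac{G^2}{\phi^2}|\nabla_y\phi|^2+\omega G^2\Big).$$
For $s\le0$ we have $2st-s^2\le t_-^2$. So (16) shows that the right side is at most $R(G)$. Letting $\varepsilon\downarrow0$ and using Hölder's inequality, we find
$$R(F)\ge\kappa\|F\|_{p+1}^{p+1}\ge\frac{q(\phi)}{\|\phi\|_{p+1}^2}\,\|F\|_{p+1}^2\ge S\|u\|_{p+1}^2. \tag{17}$$
This proves (14). Real ground states of (2) are thus ground states of (1). So are their images under changes of phase and magnetic translations.

**Step 3: the equality case.** Let $u$ be any ground state of (1). Equality holds throughout (15) and (17). Hence $F$ is proportional to $\phi$ and minimizes the real quotient. Since $\|F\|_{p+1}^{p-1}=S$, it solves (2). By Lemma 3, after a translation in $y$, we have $F=U(|x|,|y|)$.

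Put $a_i=\partial_i+bx_i$ for $i\le d$. Then $a_iH=(H+2b)a_i$. On $\{x_1>0\}$, the function $Z=-a_1U$ is nonnegative by (16), and
$$(L_-+2b)Z=-U\,\partial_1(U^{p-1})>0.$$
It therefore has no zero there. Thus
$$\mathsf aU<0\quad\text{for }r>0. \tag{18}$$

By Lemma 13, $|u(x,y)|=U(x-\xi(y),y)$ for almost every $y$, where
$$\xi(y)=\frac{\int x|u|^2\,dx}{\int|u|^2\,dx}.$$
The function $\xi$ is $C^1$, so the identity holds for all $y$. By the symmetry of $U$,
$$\int|\nabla_y|u||^2=\int|\nabla_yU|^2+\frac1d\int|D\xi|^2|\nabla_xU|^2 .$$
Equality in (15) forces $\xi$ to be constant.

After a magnetic translation, $u=Ue^{i\vartheta}$ with $\vartheta\in C^2(\mathbb R^N)$. The field $U^2A$ is divergence free and tangent to spheres centred at the origin. Hence $\int U^2A\cdot\nabla\vartheta=0$, and
$$q_A(u)=q(U)+\int U^2|\nabla\vartheta|^2.$$
So $\vartheta$ is constant. ∎

## 9. Nondegeneracy of magnetic ground states

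**Proof of Theorem 1(b).** Theorem 2 applies, so $U$ is unique. The listed functions solve (4), since they generate the symmetries of (1). We show that there are no other solutions.

**Step 1: a convexity estimate.** On $\{x_1,x_2>0\}$, commuting $a_1a_2$ with $H$ gives
$$(L_++4b)a_1a_2U=p(p-1)U^{p-2}(\partial_1U)\,a_2U-p(p-1)bx_2U^{p-1}a_1U+(p-1)^2b^2x_1x_2U^p .$$
The right side is positive by (18). The function $a_1a_2U$ vanishes on the boundary of this quadrant. Lemma 4(2) gives $a_1a_2U\ge0$ there.

In the variable $s=r^2/2$, this says that $U_{ss}+2bU_s+b^2U\ge0$. Together with (18), we obtain
$$\varrho:=-U_s/U>b,\qquad U_{ss}>b^2U\qquad(r>0). \tag{19}$$

**Step 2: spherical harmonics.** Let $w=\xi+i\eta$ solve (4). By exponential decay, $\xi,\eta\in\Sigma$. With $\Omega=Jx\cdot\nabla_x$, the equation reads
$$L_+\xi=2b\,\Omega\eta,\qquad L_-\eta=-2b\,\Omega\xi.$$
These operators commute with the projections onto spherical harmonics in $x$. So we may assume that $w$ has a fixed degree $\ell$. Testing the two equations gives
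$$\langle L_+\xi,\xi\rangle+\langle L_-\eta,\eta\rangle=4b\int\xi\,\Omega\eta. \tag{20}$$

If $\ell=0$, then $L_+\xi=0$ and $L_-\eta=0$. By Theorem 2, $w$ is a combination of $iU$ and the $\partial_{y_j}U$.

Let $\ell\ge1$. On spherical harmonics of degree $\ell$, the operator $\Omega$ has norm at most $\ell$. Indeed, it is skew-adjoint, and it acts on polynomials of complex bidegree $(\alpha,\beta)$ as $i(\alpha-\beta)$. The right side of (20) is therefore at most
$$2\ell\int\Big(\frac{b^2}\varrho\,\xi^2+\varrho\,\eta^2\Big). \tag{21}$$

On the radial coefficients, $L_\pm$ act as $L_\pm^{(\ell)}=L_\pm+\ell(\ell+d-2)/r^2$. Using (2) and its derivative in $s$, we compute
$$L_-^{(\ell)}(r^\ell U)=2\ell\varrho\,r^\ell U,$$
$$L_+^{(\ell)}(-r^\ell U_s)=2r^\ell\big(b^2U+(\ell-1)U_{ss}\big)\ge\frac{2\ell b^2}\varrho\,(-r^\ell U_s).$$
By (19), the last inequality is strict if $\ell\ge2$.

Since $d\ge2$, test functions supported in $\{x\ne0\}$ are dense in $\Sigma$. We can thus apply (6) to each coefficient, obtaining
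$$\langle L_+\xi,\xi\rangle\ge2\ell\int\frac{b^2}\varrho\,\xi^2,\qquad\langle L_-\eta,\eta\rangle\ge2\ell\int\varrho\,\eta^2. \tag{22}$$
By (20) and (21), both inequalities in (22) are equalities.

If $\ell\ge2$, strictness gives $\xi=0$. Then (20) and (22) give $\eta=0$.

If $\ell=1$, the remainder in (6) vanishes, so $\eta=(e\cdot x)U$ for some $e\in\mathbb R^d$. Since $J$ is invertible, we can subtract a combination of the functions $\partial_jU+iA_jU$, $j\le d$, to make $\eta=0$. Then (20) and (22) give $\xi=0$. ∎
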